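\documentclass{amsart}
\usepackage{enumerate}
\usepackage{amssymb}

\title[Locally free groups]{Every locally free group is at most two-dimensional}
\author{Claude}
\date{Autonomous unpublished manuscript}

\theoremstyle{definition}
\newtheorem{bigtheorem}{Theorem}
\renewcommand{\thebigtheorem}{\Alph{bigtheorem}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\rk}{\operatorname{rank}}
\newcommand{\Fix}{\operatorname{Fix}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\HEG}{\mathbf{H}}
\newcommand{\UF}{\widehat{F}}
\newcommand{\Ar}{\mathcal{A}}

\begin{document}

\keywords{locally free group, cohomological dimension, Hawaiian earring, Griffiths space, automatic continuity}
\subjclass[2020]{Primary 20J05, 20E25; Secondary 20E05, 54H11, 55Q52}

\begin{abstract}
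It is shown that every locally free group, of any cardinality, is the fundamental group of an aspherical $2$-complex. In particular its cohomological dimension is at most $2$. It follows that every planar set and every one-dimensional separable metric space is weakly homotopy equivalent to a $2$-complex. We also determine the quotients of the Griffiths double cone group, and characterize the completely metrizable slender groups by their subgroups.
\end{abstract}

\maketitle

\section{Introduction}

A group is \emph{locally free} if each of its finitely generated subgroups is free. Uncountable groups of this kind occur throughout the topology of wild spaces. Examples are the fundamental groups of the Hawaiian earring and the Menger curve \cite{CF2}, of subsets of the plane \cite{FZ}, and of the harmonic archipelago \cite{CHM}. By a theorem of Corson \cite{C1}, the last of these is also the fundamental group of the Griffiths double cone.

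Homology commutes with direct limits, so a locally free group has homological dimension at most $1$. Cohomology does not, and the classical estimate of the cohomological dimension depends on the size of the group. It is $n+2$ for a locally free group of cardinality $\aleph_n$, by Osofsky's theorem on direct limits \cite{O} applied to the augmentation ideal, and it says nothing from $\aleph_\omega$ onward. For locally finite groups such growth really occurs: in cardinality $\aleph_n$, the least dimension of a classifying space for proper actions is exactly $n+1$ \cite{DKLT}. Does the dimension of locally free groups also grow? To our knowledge this has been undecided, and for the Hawaiian earring group no bound independent of the value of $2^{\aleph_0}$ was available. We show that there is no growth at all.

\begin{bigtheorem}\label{main}
For a group $G$ the following are equivalent:
\begin{enumerate}
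\item $G$ is locally free.
\item $G$ is the union of a continuous well-ordered chain of subgroups $H_\alpha$, with $H_0$ trivial, in which each $H_{\alpha+1}$ is the union of an ascending sequence of subgroups of the form $H_\alpha * C_n$ with $C_n$ free of finite rank.
\item $G$ is the fundamental group of a connected $2$-complex each of whose finite subcomplexes collapses to a graph.
\end{enumerate}
Consequently every locally free group has geometric dimension, and hence cohomological dimension, at most $2$.
\end{bigtheorem}

Groups of cohomological dimension at most $1$ are free \cite{St}, \cite{Sw}. Thus both dimensions equal $2$ for every locally free group which is not free. The theorem also has a topological consequence.

\begin{bigtheorem}\label{spaces}
Every subset of the plane, and every one-dimensional separable metric space, is weakly homotopy equivalent to a CW complex of dimension at most $2$. In particular its singular cohomology with arbitrary local coefficients vanishes above degree $2$.
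\end{bigtheorem}

The plan of the proof of Theorem \ref{main} comes from \cite{C1}. There a group of infinite words is exhausted by a transfinite chain of subgroups closed under taking certain subwords, and maps are built along the chain. What makes this work is that a new word can be absorbed in countably many steps, however large the subgroup already reached. We prove that every locally free group has this property, although its elements need not have any description as words. Subgroups closed under subwords are replaced by subgroups which are locally free factors.

The countability statement we need is Proposition \ref{tight}. Its closest relatives are Takahasi's finiteness theorem for extensions inside a single free group \cite{T}, Bergman's theorem on equalizers of sections \cite{B}, and Sela's uniform bound on families of rigid and solid solutions \cite{Se}. None of these is used. Our proof combines an algebraic form of Morley's extraction of indiscernibles \cite{M} with the realization of finite groups of automorphisms on graphs.

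The chain in Theorem \ref{main} can also be used to build homomorphisms. A \emph{descending system} over a group $C$ is a sequence of equations
\[
x_n = w_n(x_{n+1},x_{n+2},\ldots) \qquad (n\in\omega),
\]
where $w_n$ is a finite word in elements of $C$ and the variables $x_m^{\pm1}$ with $m>n$. We call $C$ \emph{strongly Higman-complete} if every descending system over $C$ has a solution in $C$. This is a many-variable version of the Higman-completeness of Herfort and Hojka \cite{HH}. For abelian groups both notions mean cotorsion.

\begin{bigtheorem}\label{quotients}
For a group $C$ with $|C|\leq 2^{\aleph_0}$ the following are equivalent:
\begin{enumerate}
\item $C$ is strongly Higman-complete.
\item $C$ is a quotient of the fundamental group of the harmonic archipelago, or equivalently of the Griffiths double cone.
\item $C$ is the quotient of a Polish group by a dense normal subgroup.
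\end{enumerate}
\end{bigtheorem}

A group is \emph{cm-slender} if every homomorphism to it from a completely metrizable group has open kernel \cite{CoCo}. It is \emph{n-slender} if every homomorphism to it from the Hawaiian earring group factors through the projection to finitely many circles \cite{E}. Corson and Varghese characterized the locally compact analogue by forbidden subgroups. They pointed out that for cm-slender and n-slender groups such a characterization was known only in the abelian case \cite{CV}.

\begin{bigtheorem}\label{slender}
A group is cm-slender if and only if it has no nontrivial strongly Higman-complete subgroup and no subgroup admitting a non-discrete Polish group topology. A group of cardinality less than $2^{\aleph_0}$ is n-slender if and only if it is cm-slender.
\end{bigtheorem}

The first statement extends the abelian classification \cite[Theorem C]{C2} to all groups. The second was known for abelian groups \cite{CoCo} and for residually finite groups \cite{CCK}. We do not obtain a characterization of n-slender groups of cardinality $2^{\aleph_0}$ or more.

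Section \ref{factors} introduces the subgroups out of which our chains are made. Theorems \ref{main} and \ref{spaces} are proved in Section \ref{mainsection}, and Theorems \ref{quotients} and \ref{slender} in Section \ref{last}.

\section{Local factors}\label{factors}

The following consequence of the Kurosh subgroup theorem will be used without further comment: if $A$ is a free factor of a group $E$ and $L\leq E$, then $A\cap L$ is a free factor of $L$. Suppose that $E$ is free of finite rank. Then the intersection of two free factors is a free factor, and a proper inclusion of free factors increases the rank. Hence every subset of $E$ lies in a smallest free factor, and every directed family of free factors has a largest member.

We also use the Hopf property: a surjection between free groups of the same finite rank is an isomorphism. It gives the following familiar fact (cf. \cite[Lemma 24]{CHM}).

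\begin{lemma}\label{limits}
A direct limit of locally free groups is locally free.
\end{lemma}

\begin{proof}
Lift a finite subset of the limit to some term of the system. Its images in later terms generate free groups of non-increasing finite rank. Beyond a term where this rank is least, the maps between these subgroups are isomorphisms, so their limit is free.
\end{proof}

For the rest of this section $G$ is a locally free group.

\begin{definition}
A subgroup $H\leq G$ is a \emph{local factor} if $H\cap L$ is a free factor of $L$ for every finitely generated $L\leq G$.
\end{definition}

The trivial subgroup is a local factor.

\begin{lemma}\label{unions}
The union of a directed family of local factors is a local factor.
\end{lemma}

\begin{proof}
The intersections of the members with a finitely generated $L$ form a directed family of free factors of $L$, which has a largest member.
\end{proof}

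\begin{lemma}\label{finiteext}
If $H$ is a local factor and $X\subseteq G$ is finite, then $\langle H,X\rangle=H*C$ for some free subgroup $C$ of finite rank.
\end{lemma}

\begin{proof}
For a finitely generated $B\leq H$ write $\langle B,X\rangle=A_B*C_B$, where $A_B=H\cap\langle B,X\rangle$. Fix $B$ for which $C=C_B$ has least rank. Let $B\leq B'\leq H$ with $B'$ finitely generated. Since $X\subseteq\langle A_B,C\rangle$, the natural map $A_{B'}*C\to\langle B',X\rangle$ is onto. Its target has rank at least $\rk(A_{B'})+\rk(C)$ by the choice of $B$, so the map is an isomorphism. The groups $A_{B'}$ form a directed family with union $H$, and the claim follows.
\end{proof}

\section{Theorem \ref{main}}\label{mainsection}

We first outline the argument. Given a local factor $H$ and an element $g$, we want a local factor which includes $H\cup\{g\}$ and is generated over $H$ by countably many elements. Some elements are forced on us. For example, if $g=hy^2$ or $g=yhy^{-1}$ with $1\neq h\in H$, then $y$ must be adjoined. As $H$ may be uncountable, there may be uncountably many such equations.

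If uncountably many of them each required something new, then uncountably many would have the same shape. In subsection \ref{symmetric} we show that one can then find a sequence of solutions which may be permuted arbitrarily by automorphisms of the groups they generate. This gives actions of the symmetric groups $S_N$ on free groups whose ranks grow at most linearly in $N$. In subsection \ref{finitegroups} we see that such actions are very restricted, and in subsection \ref{countableext} we deduce that the third solution is generated by $H$ and the first two. The transfinite construction is carried out in subsection \ref{arbitraryext}.

\subsection{Symmetric sequences}\label{symmetric}

\begin{definition}
A sequence $s_1,s_2,\ldots$ of homomorphisms $L\to G$ is \emph{symmetric} if for every $N$ the group $S_N$ acts by automorphisms on $\langle s_1(L),\ldots,s_N(L)\rangle$ in such a way that $\sigma(s_i(y))=s_{\sigma(i)}(y)$ for all $\sigma\in S_N$, $i\leq N$ and $y\in L$.
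\end{definition}

\begin{lemma}\label{extract}
Let $G$ be locally free, let $L$ be finitely generated, and let $\{s_\alpha\}_{\alpha<\omega_1}$ be homomorphisms from $L$ to $G$. There are $\alpha_1<\alpha_2<\cdots$ such that $s_{\alpha_1},s_{\alpha_2},\ldots$ is symmetric.
\end{lemma}

\begin{proof}
Every finitely generated subgroup of $G$ embeds in $\SL_2(\mathbb{C})$, and $G$ embeds in an ultraproduct of these subgroups. So we may assume $G\leq\SL_2(K)$, where $K$ is an ultrapower of $\mathbb{C}$ and hence algebraically closed. Let $y_1,\ldots,y_r$ generate $L$, and let $v_\alpha\in K^{4r}$ list the entries of $s_\alpha(y_1),\ldots,s_\alpha(y_r)$.

The Zariski topology is Noetherian, so there is a minimal closed set $V\subseteq K^{4r}$ for which $I=\{\alpha\mid v_\alpha\in V\}$ is uncountable. By minimality, a polynomial which does not vanish on all of $V$ vanishes at $v_\alpha$ for only countably many $\alpha\in I$. Let $k$ be a countable algebraically closed subfield over which $V$ is defined. By the Nullstellensatz the set $V(k)$ of points of $V$ with coordinates in $k$ is dense in $V$. There are only countably many polynomials over a countable field. We can therefore choose $\alpha_1<\alpha_2<\cdots$ in $I$ so that, writing $u_n=v_{\alpha_n}$, every polynomial over $k(u_1,\ldots,u_{n-1})$ which vanishes at $u_n$ vanishes on $V$.

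We claim that a polynomial $f$ over $k$ which vanishes at $(u_1,\ldots,u_N)$ vanishes on $V^N$. For $N=1$ this is the choice of $u_1$. For $N>1$, the polynomial $f(u_1,\ldots,u_{N-1},\cdot)$ vanishes on $V$ by the choice of $u_N$. Thus for each $u\in V(k)$ the polynomial $f(\cdot,u)$, whose coefficients lie in $k$, vanishes at $(u_1,\ldots,u_{N-1})$. By induction it vanishes on $V^{N-1}$, and the density of $V(k)$ proves the claim.

Multiplication and inversion in $\SL_2$ are given by integer polynomials. By the claim, any relation among the elements $s_{\alpha_i}(y_j)$ with $i\leq N$ remains true when the indices $i$ are permuted. Each $\sigma\in S_N$ therefore induces an endomorphism of the group these elements generate, and these endomorphisms form the required action.
\end{proof}

\subsection{Finite groups of automorphisms}\label{finitegroups}

We use the following realization theorem \cite{Cu}.

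\begin{theorem}\label{realization}
Let a finite group $\Sigma$ act by automorphisms on a free group $D$ of finite rank. There is a finite connected graph $\Delta$, with an action of $\Sigma$ fixing a vertex $o$, and a $\Sigma$-equivariant isomorphism $D\simeq\pi_1(\Delta,o)$.
\end{theorem}

Indeed, $D\rtimes\Sigma$ acts cocompactly on a tree with finite stabilizers \cite{KPS}. The subgroup $\Sigma$ fixes a vertex, $D$ acts freely, and $\Delta$ is the quotient by $D$. Each element of $D$ is represented by a unique reduced edge loop at $o$. It is therefore fixed by $\sigma\in\Sigma$ exactly when $\sigma$ fixes every oriented edge of that loop.

\begin{lemma}\label{smallrank}
Let $N\geq5$ and let $S_N$ act on a free group $D$ with $12\rk(D)<N(N-1)$. Every element of $D$ fixed by the setwise stabilizer $S_2\times S_{N-2}$ of $\{1,2\}$ is fixed by $S_N$.
\end{lemma}

\begin{proof}
Take $\Delta$ as in Theorem \ref{realization}. Discard the edges which lie on no reduced loop at $o$, and suppress the vertices of valence $2$ other than $o$. Both operations are equivariant. Every vertex other than $o$ now has valence at least $3$. If there are $e$ edges then there are $e-\rk(D)$ such vertices, so $2e\geq3(e-\rk(D))$. Hence $\Delta$ has at most $6\rk(D)$ oriented edges.

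The subgroup $S_2\times S_{N-2}$ is maximal in $S_N$. An oriented edge which it fixes therefore has an orbit of size $1$ or $N(N-1)/2$, and the second size is too large. Apply this to the edges of the reduced loop of the given element.
\end{proof}

We shall need to treat fixed cosets as well as fixed elements. Suppose that $A$ is a free factor of a free group $E$ of finite rank. Let $t\mapsto t'$ be an isomorphism from $E$ to a second copy $E'$. The \emph{double} $D=E*_AE'$ is free of rank at most $2\rk(E)$. It has an automorphism $\kappa$ exchanging $t$ and $t'$, and normal forms show that $\Fix(\kappa)=A$. Any action on $E$ which preserves $A$ extends to an action on $D$ commuting with $\kappa$. The \emph{folding map} $D\to E$, which sends both $t$ and $t'$ to $t$, is then equivariant.

The next lemma is a relative form, for involutions, of a theorem of Dyer and Scott \cite{DS}.

\begin{lemma}\label{cosets}
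Let $E$ be free of finite rank, let $\tau$ be an automorphism of $E$ with $\tau^2=1$, and let $A$ be a $\tau$-invariant free factor. There is a free factor $B$ of $E$ such that
\[
A\cup\Fix(\tau)\subseteq B\leq\langle\, t\in E\mid \tau(t)\in tA\,\rangle.
\]
\end{lemma}

\begin{proof}
Realize the action of $\langle\kappa,\tau\rangle$ on the double $D$ by a graph $\Delta$, subdivided so that no edge is inverted. Let $\Delta^\kappa$ and $\Delta^\tau$ be the components containing $o$ of the fixed subgraphs of $\kappa$ and $\tau$. Then $\pi_1(\Delta^\kappa,o)=A$, and $\pi_1(\Delta^\tau,o)$ contains every element fixed by $\tau$. Since $\tau$ commutes with $\kappa$, it preserves $\Delta^\kappa$. The group $B_0=\pi_1(\Delta^\kappa\cup\Delta^\tau,o)$ is carried by a connected subgraph, so it is a free factor of $D$. Put $B=B_0\cap E$. This is a free factor of $E$ which includes $A\cup\Fix(\tau)$.

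Let $T=\{t\in D\mid\tau(t)\in tA\}$, and notice that $A\subseteq T$. Suppose that $p$ is a path in $\Delta^\tau$ and $q$ is a path in $\Delta^\kappa$, both from $o$ to the same vertex. Then $[pq^{-1}]\in T$, because
\[
\tau([pq^{-1}])=[pq^{-1}]\,[q\,\tau(q)^{-1}].
\]
For each vertex $v$ of $\Delta^\kappa\cap\Delta^\tau$ choose such paths $p_v$ and $q_v$ ending at $v$, constant when $v=o$. A loop in $\Delta^\kappa\cup\Delta^\tau$ at $o$ is a concatenation of paths $e$, each lying in one of the two subgraphs and running between vertices $v,w$ of their intersection. Its class is the product of the elements $[q_veq_w^{-1}]$. If $e$ lies in $\Delta^\kappa$ then this element is in $A$. If $e$ lies in $\Delta^\tau$ then it equals $[p_vq_v^{-1}]^{-1}[p_veq_w^{-1}]$, which is in $\langle T\rangle$. Thus $B_0\leq\langle T\rangle$. The folding map fixes $B$ pointwise and sends $T$ into $T\cap E$, so $B\leq\langle T\cap E\rangle$.
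\end{proof}

\subsection{Countable extensions}\label{countableext}

In this subsection $G$ is locally free and $H$ is a local factor of $G$.

\begin{definition}
Let $X\subseteq G$ be finite. A finitely generated subgroup $L\leq G$ is \emph{$X$-tight} if $X\subseteq L$ and no proper free factor of $L$ includes $(H\cap L)\cup X$.
\end{definition}

\begin{proposition}\label{tight}
For each finite $X\subseteq G$ there is a countable $Y\subseteq G$ such that $\langle H,Y\rangle$ includes every $X$-tight subgroup.
\end{proposition}

\begin{proof}
Suppose not. Then we can recursively choose $X$-tight subgroups $L_\alpha$, for $\alpha<\omega_1$, such that $L_\alpha$ is not included in $\langle H,\bigcup_{\beta<\alpha}L_\beta\rangle$. Choose a basis of each $L_\alpha$ extending a basis of $H\cap L_\alpha$, and write the elements of $X$ as words in it. There are countably many possibilities for the two ranks and these words. Passing to an uncountable subfamily, we obtain a free group $L$ of finite rank $r$, a subgroup $A\leq L$, and isomorphisms $s_\alpha:L\to L_\alpha$ such that $s_\alpha(A)=H\cap L_\alpha$ and $s_\alpha^{-1}\upharpoonright X$ does not depend on $\alpha$.

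Apply Lemma \ref{extract}, and rename the resulting subsequence $s_1,s_2,\ldots$, with images $L_1,L_2,\ldots$. Put $E_N=\langle L_1,\ldots,L_N\rangle$. By the choice of the $L_\alpha$ we have
\begin{equation}\label{new}
L_3\not\leq\langle H,E_2\rangle.
\end{equation}
The action of $S_N$ on $E_N$ fixes $X$ pointwise. Let $A_N$ be the smallest free factor of $E_N$ which includes $s_1(A),\ldots,s_N(A)$. It is $S_N$-invariant. Since $H\cap E_N$ is a free factor of $E_N$, we have $A_N\leq H$. Since $A_N\cap E_2$ is a free factor of $E_2$, we have $A_2\leq A_N$ for $N\geq2$.

Let $\tau$ be the automorphism of $E_2$ induced by the transposition $(1\;2)$, and put $T=\{t\in E_2\mid\tau(t)\in tA_2\}$. By Lemma \ref{cosets} there is a free factor $B$ of $E_2$ with $A_2\cup X\subseteq B\leq\langle T\rangle$. Then $B\cap L_2$ is a free factor of $L_2$ which includes $(H\cap L_2)\cup X$. As $L_2$ is $X$-tight, it follows that
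\begin{equation}\label{generated}
L_2\leq\langle T\rangle.
\end{equation}

Now take $N=24r+5$ and let $D$ be the double of $E_N$ along $A_N$. Its rank is at most $2rN$, so Lemma \ref{smallrank} applies to the action of $S_N$ on $D$. Let $t\in T$ and consider $t(t')^{-1}\in D$. The permutations of $\{3,\ldots,N\}$ fix $E_2$ pointwise, so they fix this element. The transposition $(1\;2)$ fixes it as well, since it sends $t$ to $ta$ for some $a\in A_2$, and $a=a'$. Hence $\sigma=(2\;3)$ fixes it. The equation $\sigma(t)(\sigma(t)')^{-1}=t(t')^{-1}$ can be rewritten as
\[
t^{-1}\sigma(t)=(t^{-1}\sigma(t))',
\]
so $t^{-1}\sigma(t)\in A_N\leq H$. We have shown that $\sigma(T)\subseteq\langle H,E_2\rangle$. By \eqref{generated} we get $L_3=\sigma(L_2)\leq\langle H,E_2\rangle$, contradicting \eqref{new}.
\end{proof}

\begin{proposition}\label{absorb}
For each $g\in G$ there is a countable set $Y\subseteq G$ containing $g$ such that $\langle H,Y\rangle$ is a local factor.
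\end{proposition}

\begin{proof}
By Proposition \ref{tight} we can choose countable sets $\{g\}=Y_0\subseteq Y_1\subseteq\cdots$ such that $\langle H,Y_{n+1}\rangle$ includes every $X$-tight subgroup for every finite $X\subseteq Y_n$. Put $Y=\bigcup_nY_n$ and $H^+=\langle H,Y\rangle$.

Let $L\leq G$ be finitely generated and let $Z\subseteq H^+\cap L$ be finite. Let $B_Z$ be the smallest free factor of $L$ including $Z$. We claim that $B_Z\leq H^+$. Choose finite sets $Z_0\subseteq H$ and $X\subseteq Y$ with $Z\subseteq\langle Z_0,X\rangle$, and put $M=\langle B_Z,Z_0,X\rangle$. A free factor of $M$ which includes $(H\cap M)\cup X$ includes $Z$. Its intersection with $B_Z$ is then a free factor of $B_Z$ including $Z$, and so is all of $B_Z$. This free factor therefore equals $M$. Hence $M$ is $X$-tight, and $B_Z\leq M\leq H^+$.

Thus $H^+\cap L$ is the union of the directed family of free factors $B_Z$, and so is a free factor of $L$.
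\end{proof}

\subsection{Arbitrary extensions}\label{arbitraryext}

\begin{proposition}\label{chain}
Let $H$ be a local factor of a locally free group $G$. There is a continuous chain $\{H_\alpha\}_{\alpha\leq\lambda}$ of local factors, with $H_0=H$ and $H_\lambda=G$, in which each $H_{\alpha+1}$ is the union of an ascending sequence of subgroups $H_\alpha*C_{\alpha,n}$ with $C_{\alpha,n}$ free of finite rank.
\end{proposition}

\begin{proof}
At limit ordinals take unions, using Lemma \ref{unions}. If $H_\alpha\neq G$, apply Proposition \ref{absorb} to $H_\alpha$ and some $g\notin H_\alpha$. This gives a strictly larger local factor $H_{\alpha+1}=\langle H_\alpha,y_0,y_1,\ldots\rangle$. By Lemma \ref{finiteext} each $\langle H_\alpha,y_0,\ldots,y_n\rangle$ has the form $H_\alpha*C_{\alpha,n}$. The recursion ends because $G$ is a set.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
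That (1) implies (2) is Proposition \ref{chain} with $H$ trivial.

Assume (2), and write $H_{\alpha+1}=\bigcup_n(H_\alpha*C_{\alpha,n})$. Take pairwise disjoint finite sets of symbols $X_{\alpha,n}$, with $X_{\alpha,n}$ naming a basis of $C_{\alpha,n}$. By induction, the symbols with first index less than $\alpha$ name a generating set of $H_\alpha$. Since $C_{\alpha,n}\leq H_\alpha*C_{\alpha,n+1}$, for each $x\in X_{\alpha,n}$ we can choose a relation
\[
x=w_x
\]
which holds in $G$, where $w_x$ is a word in $X_{\alpha,n+1}$ and the symbols with first index less than $\alpha$.

We claim that the symbols and relations with first index less than $\alpha$ present $H_\alpha$. This is clear at $0$ and passes to limit ordinals. Suppose it holds for $\alpha$. Adjoin the symbols of $X_{\alpha,n}$ for $n\leq m$, together with the relations of those symbols for which $n<m$. Eliminating $X_{\alpha,0},\ldots,X_{\alpha,m-1}$ in turn shows that the result presents $H_\alpha*C_{\alpha,m}$. The direct limit over $m$ gives the claim for $\alpha+1$. Thus all the symbols and relations together present $G$. Let $\mathcal{K}$ be the presentation complex.

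Consider a finite subcomplex of $\mathcal{K}$ which has a $2$-cell. Among the relations $x=w_x$ of its $2$-cells, choose one with $x\in X_{\alpha,n}$ where $\alpha$ is as large as possible and, subject to this, $n$ is as small as possible. The edge $x$ occurs once in this relation and in no other relation of the subcomplex, so the $2$-cell can be collapsed through $x$. Repeating this, we collapse the subcomplex to a graph. So (3) holds.

Assume (3). Then $G$ is the direct limit of the fundamental groups of the finite connected subcomplexes containing a base vertex. These groups are free, so (1) follows from Lemma \ref{limits}. Moreover, a map from a sphere of dimension at least $2$ has image in one of these subcomplexes and is null-homotopic there. Hence the complex is aspherical, which proves the last assertion.
\end{proof}

\begin{proof}[Proof of Theorem \ref{spaces}]
Treating each path component separately, we may assume that the space is path connected. One-dimensional separable metric spaces are aspherical \cite{CF1} and have locally free fundamental groups \cite{CF2}. Planar sets are aspherical \cite{CCZ} and have locally free fundamental groups \cite{FZ}. A CW approximation of the space is therefore a $K(G,1)$ with $G$ locally free. By Theorem \ref{main} it is homotopy equivalent to a complex of dimension at most $2$.
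\end{proof}

\section{Theorems \ref{quotients} and \ref{slender}}\label{last}

Subsection \ref{background} recalls the groups involved and shows that certain quotients are strongly Higman-complete. In subsection \ref{extending} we use Proposition \ref{chain} to produce homomorphisms to an arbitrary strongly Higman-complete group. The theorems are deduced in subsection \ref{conclusion}.

\subsection{Background}\label{background}

Let $F_N$ be free on $a_0,\ldots,a_{N-1}$. Let $\UF$ be the inverse limit of the $F_N$ under the maps which delete the last generator, with projections $p_N:\UF\to F_N$. This is Higman's unrestricted free product \cite{Hig}. It is a Polish group in which the $a_n$ generate a dense subgroup. If $L\leq\UF$ is finitely generated then the ranks of the groups $p_N(L)$ are non-decreasing and bounded. By the Hopf property, $p_N$ is injective on $L$ for all large $N$. In particular $\UF$ is locally free.

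The Hawaiian earring group $\HEG$ consists of those $g\in\UF$ such that, for each $j$, the number of occurrences of $a_j^{\pm1}$ in the reduced word $p_N(g)$ is bounded as $N$ varies (see \cite{E}). Let $\HEG^m$ be the subgroup of elements in whose projections $a_0,\ldots,a_{m-1}$ never occur. Then $\HEG=F_m*\HEG^m$, and a group is n-slender exactly when each homomorphism to it from $\HEG$ kills some $\HEG^m$. The fundamental group of the harmonic archipelago is $\Ar=\HEG/\langle\langle a_0,a_1,\ldots\rangle\rangle$ (see \cite{CHM}). It is isomorphic to that of the Griffiths double cone \cite{C1}.

A quotient of a strongly Higman-complete group is strongly Higman-complete, as one sees by lifting coefficients. A descending system has \emph{partial solutions} $(x_n^{(m)})_{n\in\omega}$, obtained by setting $x_n^{(m)}=1$ for $n\geq m$ and computing the other values from the first $m$ equations. In a Hausdorff topological group any cluster point of the partial solutions is a solution. So compact groups, and hence cotorsion abelian groups, are strongly Higman-complete. Conversely, a Higman-complete abelian group is cotorsion \cite{HH}.

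The following lemma is the usual nested word argument of \cite{Hig} and \cite{HH}, carried out with many variables.

\begin{lemma}\label{solve}
A group $C$ is strongly Higman-complete in each of the following cases:
\begin{enumerate}[(i)]
\item there is a surjective homomorphism $\phi:P\to C$ with dense kernel, where $P$ is Polish;
\item there is a homomorphism $\phi$ with domain $\HEG$, and an $N\in\omega$, such that $\phi(\HEG^m)=C$ for all $m\geq N$.
\end{enumerate}
\end{lemma}

\begin{proof}
Given a descending system $x_n=w_n$ over $C$, we lift its coefficients through $\phi$ and solve the lifted system $x_n=\tilde w_n$.

(i) Fix a complete compatible metric $d$ on $P$. Suppose that $\tilde w_0,\ldots,\tilde w_{m-1}$ have been chosen. Set $x_j=1$ for $j>m$. The first $m$ equations then express $x_0,\ldots,x_m$ as continuous functions of $x_m$. The value $x_m=1$ gives the $m$-th partial solution, and the value $x_m=\tilde w_m(1,1,\ldots)$ gives the next one. Every fiber of $\phi$ is dense. We can thus lift the finitely many coefficients of $w_m$ so close to $1$ that $d(x_n^{(m)},x_n^{(m+1)})<2^{-m}$ for all $n\leq m$. The partial solutions converge to a solution.

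(ii) Lift the coefficients of $w_m$ to $\HEG^{N+m}$. Then $p_j(x_n^{(m)})$ is independent of $m$ for $m\geq j$, so the partial solutions converge in $\UF$ to a solution $(x_n)$. No letter $a_j$ with $j<N+n$ occurs in a projection of $x_n$. Given $n$ and $j$, finitely many substitutions express $x_n$ as a finite word in elements of $\HEG$ and the $x_m$ with $m>j$. This bounds the number of occurrences of $a_j^{\pm1}$ in the projections of $x_n$. So $x_n\in\HEG^N$, and $(\phi(x_n))$ is a solution in $C$.
\end{proof}

\subsection{Extending homomorphisms}\label{extending}

\begin{proposition}\label{extend}
Let $H$ be a local factor of a locally free group $G$ and let $C$ be strongly Higman-complete. Every homomorphism $H\to C$ extends to $G$.
\end{proposition}

\begin{proof}
We extend along the chain of Proposition \ref{chain}, taking unions at limit ordinals. Suppose $\phi:H_\alpha\to C$ has been defined. Introduce a variable for each element of a basis of $C_{\alpha,0}$, then of $C_{\alpha,1}$, and so on. Each basis element of $C_{\alpha,n}$ is a word in $H_\alpha$ and the basis of $C_{\alpha,n+1}$. Applying $\phi$ to the coefficients of these words gives a descending system over $C$, to which we append equations $x_j=1$ if there are only finitely many variables. A solution defines homomorphisms $H_\alpha*C_{\alpha,n}\to C$ extending $\phi$, and the equations say that each is extended by the next. Their union is defined on $H_{\alpha+1}$.
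\end{proof}

Fix a family $\mathcal{S}$ of $2^{\aleph_0}$ infinite subsets of $\omega$ with pairwise finite intersections. For $S\in\mathcal{S}$ let $W_S\in\HEG$ be the product of the $a_n$ with $n\in S$, in increasing order.

\begin{lemma}\label{bigfactor}
The elements $a_n$ $(n\in\omega)$ and $W_S$ $(S\in\mathcal{S})$ freely generate a local factor of $\UF$.
\end{lemma}

\begin{proof}
Let $S_1,\ldots,S_k\in\mathcal{S}$ be distinct, and take $m$ so large that no two of them share an element $n\geq m$. Put $B=\langle a_0,\ldots,a_{m-1},W_{S_1},\ldots,W_{S_k}\rangle$. For large $N$, the group $p_N(B)$ is generated by $a_0,\ldots,a_{m-1}$ and the products of $k$ disjoint nonempty sets of the remaining generators. It is thus a free factor of $F_N$ of rank $m+k$. In particular the listed generators of $B$ form a basis.

Let $L\leq\UF$ be finitely generated, and take $N$ so large that $p_N$ is also injective on $\langle B,L\rangle$. Since $p_N(B)$ is a free factor of $p_N(\langle B,L\rangle)$, the group $B$ is a free factor of $\langle B,L\rangle$. So $B\cap L$ is a free factor of $L$, and $B$ is a local factor. The groups $B$ form a directed family, and Lemma \ref{unions} finishes the proof.
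\end{proof}

\begin{lemma}\label{hit}
Let $C$ be strongly Higman-complete and let $Z\subseteq C$ with $|Z|\leq2^{\aleph_0}$. There is a homomorphism $\phi:\UF\to C$ which kills every $a_n$ and satisfies $Z\subseteq\phi(\HEG)$.
\end{lemma}

\begin{proof}
On the free group of Lemma \ref{bigfactor}, send each $a_n$ to $1$ and send the $W_S$ onto $Z\cup\{1\}$. Extend by Proposition \ref{extend}.
\end{proof}

\subsection{Quotients and slenderness}\label{conclusion}

\begin{proof}[Proof of Theorem \ref{quotients}]
Assume (1) and apply Lemma \ref{hit} with $Z=C$. The kernel of $\phi$ is dense in $\UF$, which gives (3). The restriction of $\phi$ to $\HEG$ is onto and factors through $\Ar$, which gives (2).

Conversely, (3) implies (1) by Lemma \ref{solve} (i). Each $\HEG^m$ maps onto $\Ar$, so (2) implies (1) by Lemma \ref{solve} (ii).
\end{proof}

\begin{proof}[Proof of Theorem \ref{slender}]
If a subgroup of $G$ admits a non-discrete Polish group topology, then its inclusion shows that $G$ is not cm-slender. If $G$ has a nontrivial strongly Higman-complete subgroup, then Lemma \ref{hit} gives a homomorphism $\phi:\UF\to G$ which kills every $a_n$ and is nontrivial on $\HEG$. Its kernel is dense and proper, hence not open, and includes no $\HEG^m$. So $G$ is neither cm-slender nor n-slender.

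Suppose now that $\phi:P\to G$ has non-open kernel, with $P$ completely metrizable. Choose a sequence outside $\ker(\phi)$ converging to $1$. Replacing $P$ by the closed subgroup which this sequence generates, we may assume that $P$ is Polish, and $R=\ker(\phi)$ is still not open. If $R$ is closed then $P/R$ is a non-discrete Polish group which embeds in $G$. Otherwise $\overline{R}/R$ is nontrivial, embeds in $G$, and is strongly Higman-complete by Lemma \ref{solve} (i). This proves the first statement.

Let $|G|<2^{\aleph_0}$. A non-discrete Polish group has cardinality $2^{\aleph_0}$. It therefore remains only to show that if $G$ is not n-slender, then it has a nontrivial strongly Higman-complete subgroup. Let $\phi:\HEG\to G$ kill no $\HEG^m$. The descending sequence $\phi(\HEG^m)$ is eventually constant, by the following argument of Cannon and Conner \cite[Theorem 4.4]{CC}. Otherwise there are $m_0<m_1<\cdots$ and $U_k\in\HEG^{m_k}$ with $\phi(U_k)\notin\phi(\HEG^{m_{k+1}})$. The infinite products $U_0^{\epsilon_0}U_1^{\epsilon_1}\cdots$, for $\epsilon\in\{0,1\}^\omega$, then have distinct images, as one sees from the first index at which two sequences differ. This contradicts $|G|<2^{\aleph_0}$. The eventual value of $\phi(\HEG^m)$ is nontrivial, and it is strongly Higman-complete by Lemma \ref{solve} (ii).
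\end{proof}

We close by showing that strongly Higman-complete subgroups cannot be detected among abelian subgroups. Recall that a nontrivial cotorsion group has torsion or includes $\mathbb{Q}$ or a group $\mathbb{Z}_p$ of $p$-adic integers. Abelian subgroups of a locally free group are torsion-free and locally cyclic, so of these possibilities only $\mathbb{Q}$ needs to be excluded.

\begin{proposition}
There is a nontrivial locally free, strongly Higman-complete group with no subgroup isomorphic to $\mathbb{Q}$.
\end{proposition}

\begin{proof}
We use a theorem of Baumslag and Steinberg \cite{BS}. Let $L$ be free of finite rank and let $u\in L$ be neither a proper power nor a member of a basis. If $\psi$ maps $L$ to a free group and $\psi(u)=y^k$ with $k\geq2$, then $\rk\langle\psi(L),y\rangle<\rk(L)$.

Let $G$ be locally free and let $Q\leq G$ be isomorphic to $\mathbb{Q}$. Consider the finitely generated $L\leq G$ which meet $Q$ nontrivially and lie in no finitely generated subgroup of smaller rank. Every finite subset of $G$ lies in such an $L$. Write $L\cap Q=\langle u\rangle$. Roots are unique in $G$, so every root of $u$ lies in $Q$, and $u$ is not a proper power in $L$. As $u$ is a square in $G$, the quoted theorem shows that $u$ belongs to a basis of $L$. Thus $G/\langle\langle Q\rangle\rangle$ is the direct limit of the free groups $L/\langle\langle L\cap Q\rangle\rangle$, and is locally free by Lemma \ref{limits}.

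Start with the locally free group $\Ar$ and repeat this operation transfinitely, taking direct limits at limit ordinals. We reach a locally free quotient $C$ with no subgroup isomorphic to $\mathbb{Q}$. By Theorem \ref{quotients}, $C$ is strongly Higman-complete and $\Ar$ maps onto the compact group $\mathbb{Z}_2$ of $2$-adic integers. Every homomorphism $\mathbb{Q}\to\mathbb{Z}_2$ is trivial, so this surjection descends through each stage. Hence $C$ is nontrivial.
\end{proof}

\end{document}
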